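\documentclass[letterpaper,10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Maximum entropy sandwiches for random graphs with given degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a uniformly random graph with a given degree sequence lies between two graphs with independent edges, both drawn from small perturbations of the maximum entropy distribution with those expected degrees. The only hypothesis concerns the covariance matrix $J$ of the degrees, a symmetric diagonally dominant positive matrix: the norm of its inverse should be at most a small multiple of $1/\log n$. The perturbations have order $\sqrt{\|J^{-1}\|\log n}$. For regular graphs, this gives the Kim--Vu sandwich theorem with an error term of optimal order. Other applications include dense irregular and power-law degree sequences, bipartite graphs, and factors of expanders.
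\end{abstract}

\section{Introduction}

For $n\geq 3$ and $\beta\in\R^n$, the \emph{$\beta$-model} $G(\beta)$ is the random graph on $\{1,\dots,n\}$ in which each pair $ij$ is an edge, independently, with probability
\[
p_{ij}=\frac{\exp(\beta_i+\beta_j)}{1+\exp(\beta_i+\beta_j)}.
\]
We say that $\beta$ \emph{fits} $d=(d_1,\dots,d_n)$ if $\sum_{j\neq i}p_{ij}=d_i$ for all $i$. In that case $G(\beta)$ has the largest entropy among random graphs with expected degrees $d$. Such a $\beta$ is unique, and it exists exactly when some symmetric matrix with zero diagonal and all other entries in $(0,1)$ has row sums $d$ \cite{BH,RPF}. The covariance matrix $J$ of the degrees of $G(\beta)$ is given by
\[
J_{ij}=p_{ij}(1-p_{ij})\quad\text{for } i\neq j,\qquad J_{ii}=\sum_{j\neq i}J_{ij}.
\]
It is symmetric, positive and diagonally balanced. Hillar, Lin and Wibisono \cite{HLW} found the sharp bound on $\|J^{-1}\|_\infty$ for such matrices. Their aim was to show that one degree sequence determines the parameters of a maximum entropy distribution (see also \cite{CDS,HW}).

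The $\beta$-model is commonly used in place of $G_d$, the uniformly random simple graph with degree sequence exactly $d$, whose edges are dependent. In this paper, we show that a bound on $J^{-1}$ justifies this substitution for all monotone graph properties at once.

Conditioned on having degrees $d$, the graph $G(\beta)$ is distributed as $G_d$. This fact is behind the theorems of Chatterjee, Diaconis and Sly \cite{CDS} and of Barvinok and Hartigan \cite{BH} on the large-scale structure of dense $G_d$, and behind the recent extension to lower densities by Mehrdad \cite{Meh}. However, the conditioning event is exponentially unlikely, so only exponentially unlikely events can be transferred in this way.

For regular graphs much more is known. Kim and Vu \cite{KV} conjectured that when $d\gg\log n$, the random $d$-regular graph $G_{n,d}$ can be coupled to lie between two binomial random graphs of density $(1\pm o(1))d/n$. The lower inclusion was proved in \cite{KV,DFRS} for $d=o(n)$. Gao, Isaev and McKay obtained both inclusions for dense, nearly regular sequences \cite{GIM1}, and then for $d\gg\log^4 n$ \cite{GIM2}. The full conjecture was proved by Behague, Il'kovi\v{c} and Montgomery \cite{BIM}. For degrees that are far from regular, Gao and Ohapkin \cite{GO2} proved a lower inclusion, which is asymptotically tight when $\max_i d_i^2\ll\sum_i d_i$. We know of no earlier tight two-sided result for such sequences.

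Our main theorem makes no regularity or density assumption. We write $\beta\pm\eps$ for the vector with entries $\beta_i\pm\eps$, and $\|\cdot\|_2$ for the spectral norm. Since $J$ is symmetric, $\|J^{-1}\|_2\leq\|J^{-1}\|_\infty$.

\begin{theorem}\label{Thm:Main}
For every $k\geq1$ there is a constant $C$ with the following property. Let $d$ be the degree sequence of a graph on $n$ vertices, let $\beta$ fit $d$, and suppose that
\[
\eps:=C\sqrt{\|J^{-1}\|_2\,\log n}\;\leq\;1 .
\]
Then there is a coupling in which
\[
G(\beta-\eps)\;\subseteq\;G_d\;\subseteq\;G(\beta+\eps)
\]
with probability at least $1-n^{-k}$.
\end{theorem}

For a regular sequence of density $p$, we have $J=p(1-p)\big((n-2)I+\ones\ones^\top\big)$, whose least eigenvalue is $(n-2)p(1-p)$. The theorem then takes the following form.

\begin{corollary}\label{Cor:Regular}
For every $k\geq 1$ there is a constant $C$ such that the following holds. Let $nd$ be even and $p=d/(n-1)$, and suppose that $np(1-p)\geq C^2\log n$. Then there is a coupling in which, with probability at least $1-n^{-k}$,
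\[
G(n,p-\delta)\subseteq G_{n,d}\subseteq G(n,p+\delta),\qquad \delta=C\sqrt{\frac{p(1-p)\log n}{n}}.
\]
\end{corollary}

\begin{remark}
The order of $\delta$ is best possible. When $np(1-p)\gg\log n$, the extreme degrees of $G(n,p)$ differ from the mean degree by order $\sqrt{np(1-p)\log n}$ \cite[Ch.~3]{Bol}, and the inclusions require $n\delta$ to cover this difference. Corollary~\ref{Cor:Regular} implies the theorem of \cite{BIM}, which our proof does not use. To our knowledge the optimal error term is new. \qed
\end{remark}

One might hope that large degrees, or a large diagonal of $J$, would be enough in Theorem~\ref{Thm:Main}. The next example shows that they are not.

\begin{example}\label{Ex:Split}
Let $n=2m$ with $m$ even. Take a clique on a set $U$ of $m$ vertices, a single edge inside the complementary set $W$, and an $(m/2)$-regular bipartite graph between $U$ and $W$. Let $d$ be the resulting degree sequence. Comparing the degree sums of $U$ and $W$ shows that every graph with degrees $d$ satisfies
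\[
\#\{\text{edges inside }W\}+\#\{\text{non-edges inside }U\}=1 .
\]
Spreading this unit evenly over the pairs inside $U$ and $W$ shows that some $\beta$ fits $d$. The same identity holds in expectation for $G(\beta)$. By symmetry, pairs between $U$ and $W$ have probability $\frac12+O(1/m)$, so $J_{ii}\sim m/4$ for all $i$. It also follows that each pair contributes $O(m^{-2})$ to the expectation. Hence, with probability bounded away from zero, $G(\beta-1)$ has two edges inside $W$ or $G(\beta+1)$ has two non-edges inside $U$. The conclusion of Theorem~\ref{Thm:Main} therefore fails even for $\eps=1$. \qed
\end{example}

Our second result concerns a single edge, for which the error is smaller. Asymptotic edge probabilities were previously known when all $p_{ij}$ are bounded away from $0$ and $1$ \cite{IM}, for nearly regular sequences \cite{LW}, and for sparse sequences \cite{GO1}.

\begin{theorem}\label{Thm:Edge}
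There is an absolute constant $C$ such that if $\beta$ fits the degree sequence $d$ of a graph and $\|J^{-1}\|_2\log n\leq 1/C$, then for all $i\neq j$,
\[
\left|\log\frac{\P(ij\in G_d)}{\P(ij\notin G_d)}-\beta_i-\beta_j\right|\leq C\,\|J^{-1}\|_2\log n .
\]
\end{theorem}

Both results are proved for random subgraphs of an arbitrary graph; the general sandwich theorem is Theorem~\ref{Thm:General}. As in \cite{GIM1,BIM}, we delete non-edges of a hidden copy of $G_d$ one at a time, and we estimate the conditional probability that a surviving pair is an edge. As in \cite{GIM2,BIM}, the estimate comes from switching along long alternating cycles, and as in \cite{BIM}, we analyze the deletions with the hidden graph held fixed.

The new step is to choose the cycle by a random walk whose rates come from the maximum entropy distribution. The equations $\sum_jp_{ij}=d_i$ say exactly that the stationary distribution of this walk is uniform, whatever the hidden graph may be. In Section~\ref{Sec:Walk} we define the walk and bound the inverse of its generator, a nonsymmetric diagonally balanced matrix. Section~\ref{Sec:Switch} shows that edge probabilities are determined by the stationary vector, and Section~\ref{Sec:Stationary} shows that this vector stays nearly constant during the deletions. The coupling is built in Section~\ref{Sec:Proof}. Section~\ref{Sec:Problems} lists some questions that remain.

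\section{Applications}\label{Sec:App}

Let $\mathcal{A}$ be any graph property that is preserved by adding edges. Under the hypotheses of Theorem~\ref{Thm:Main},
\[
\P\big(G(\beta-\eps)\in\mathcal{A}\big)-n^{-k}\;\leq\;\P(G_d\in\mathcal{A})\;\leq\;\P\big(G(\beta+\eps)\in\mathcal{A}\big)+n^{-k}.
\]
Thus results on Hamiltonicity, coloring, percolation or subgraph counts for independent edges pass to $G_d$, provided that they tolerate the perturbation. In statistical terms, the $p$-value of an increasing statistic under the null model $G_d$ lies, up to $n^{-k}$, between its $p$-values under two $\beta$-models.

To apply the theorem one needs a bound on $J^{-1}$. The main result of \cite{HLW} states that a symmetric diagonally dominant matrix with entries at least $\ell>0$ satisfies $\|J^{-1}\|_\infty\leq\frac{3n-4}{2\ell(n-2)(n-1)}$. This gives the following.

\begin{corollary}
If $p_{ij}(1-p_{ij})\geq\ell$ for all $i\neq j$, and $\ell n/\log n$ is sufficiently large, then the conclusion of Theorem~\ref{Thm:Main} holds with $\eps=O\big(\sqrt{\log n/(\ell n)}\big)$.
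\end{corollary}

With $\ell$ constant, this covers the tame sequences of \cite{BH} and the dense sequences of \cite{CDS}. We next give a condition that can be read off from the degrees and allows the $p_{ij}$ to approach both $0$ and $1$. Write $\Delta=\max_id_i$, $M=\sum_id_i$ and $d(U)=\sum_{i\in U}d_i$.

\begin{proposition}\label{Prop:Hubs}
Let $d$ be a degree sequence with positive entries.
\begin{enumerate}[{\bf (a)}]
\item If $d(U)\leq M/4$ whenever $|U|\leq2\Delta$, then some $\beta$ fits $d$, and the least eigenvalue of $J$ is at least $\frac1{64}\min_id_i-\frac12$.
\item If the $\Delta$ largest degrees have sum $o(M)$ as $n\to\infty$, then $\exp(\beta_i)=(1+o(1))\,d_i/\sqrt M$, uniformly in $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
A fitting $\beta$ exists provided that $d(U)-d(W)<|U|(n-1-|W|)$ for all disjoint sets $U,W$ that are not both empty \cite{RPF}. This is clear if $U=\emptyset$ or $n-1-|W|>\Delta$. Otherwise the complement of $W$ has at most $2\Delta$ elements, so $d(U)\leq M/4<d(W)$, and the inequality holds again.

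Put $x_i=\exp(\beta_i)$, $X_U=\sum_{i\in U}x_i$ and $X=\sum_ix_i$. Assume that $x_1$ is the largest $x_i$. Let $U$ consist of $1$ and of all $j$ with $x_1x_j>1$, and let $B$ be its complement. Each $j\in U\setminus\{1\}$ has $p_{1j}>\frac12$, so $|U|\leq2\Delta$. Since $x_ix_j\leq1$ whenever $j\in B$,
\begin{equation}\label{Eq:Light}
X_B^2\geq d(B)-d(U)\geq M/2\qquad\text{and}\qquad X_UX_B\leq 2d(U).
\end{equation}
Hence $X\leq2X_B$. For $y\in\R^n$, set $\Phi=\sum_i\sum_{j\in B}x_ix_j(y_i+y_j)^2$. We have $J_{ij}\geq x_ix_j/4$ for $j\in B$ and $i\neq j$, and therefore
\[
y^\top Jy=\sum_{i<j}J_{ij}(y_i+y_j)^2\geq\tfrac18\big(\Phi-4|y|_2^2\big).
\]
The terms with $i\in B$ give $\Phi\geq2X_B\sum_{j\in B}x_jy_j^2$. Using $y_i^2\leq2(y_i+y_j)^2+2y_j^2$, we get
\[
X_B\sum_ix_iy_i^2\leq2\Phi+2X\sum_{j\in B}x_jy_j^2\leq4\Phi .
\]
As $d_i\leq x_iX\leq 2x_iX_B$, it follows that $\sum_id_iy_i^2\leq8\Phi$. This proves {\bf (a)}.

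For {\bf (b)}, fix $\theta\in(0,1)$ and define $U$ by $x_1x_j>\theta$ instead. Then $|U|\leq1+2\Delta/\theta$, so $d(U)=o(M)$, and \eqref{Eq:Light} gives $x_i\leq X_U=o(X_B)$. Thus $(1-o(1))x_iX/(1+\theta)\leq d_i\leq x_iX$. Since $\theta$ is arbitrary, $d_i=(1+o(1))x_iX$, and summing gives $M=(1+o(1))X^2$.
\end{proof}

In case {\bf (b)}, if $\min_id_i\gg\log n$, then $G_d$ lies between two graphs with independent edges of probability
\[
(1\pm o(1))\frac{d_id_j}{M+d_id_j}.
\]
This applies to power laws $d_i\asymp r(n/i)^a$ with fixed $0<a<1$ and $\log n\ll r\ll n^{1-a}$, including those of infinite variance.

Finally, Theorem~\ref{Thm:General} applies to graphs $H$ other than the complete graph. Consider a uniformly random subgraph of $H$ that keeps exactly a fraction $p$ of the edges at every vertex, assuming that one exists. It lies between two bond percolations on $H$ with parameters $p\pm O(\eps)p(1-p)$, where $\eps=\sqrt{\log n/\lambda}$ is assumed small and $\lambda$ is as follows.

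If $H$ is $r$-regular and all but one of its adjacency eigenvalues have modulus at most $(1-\gamma)r$, we may take $\lambda=\gamma rp(1-p)$. This is a sandwich theorem for random regular factors of any expander. If $H=K_{n_1,n_2}$ with $2\leq n_1\leq n_2$, we may take $\lambda=n_1p(1-p)$. This extends the biregular sandwich theorem of Klimo\v{s}ov\'a, Reiher, Ruci\'nski and \v{S}ileikis \cite{KRRS} to the whole range $n_1p(1-p)\gg\log n$.

\section{The Alternating Walk and Its Inverse}\label{Sec:Walk}

We now pass to the general setting. Let $H=(V,E)$ be a simple graph on $n\geq3$ vertices and let $p\in(0,1)^E$. Put $q_e=1-p_e$ and $w_e=p_eq_e$. Let $G(p)$ contain each $e\in E$ independently with probability $p_e$. Define
\[
\Omega=\Big\{A\subseteq E:\ \deg_A(v)=\sum_{e\ni v}p_e\ \text{ for all }v\in V\Big\}.
\]
We assume that $\Omega\neq\emptyset$, and we write $G^*(p)$ for $G(p)$ conditioned to lie in $\Omega$.

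Let $J$ and $L$ be the signless Laplacian and the Laplacian of $H$ with weights $w$, so that
\[
y^\top Jy=\sum_{uv\in E}w_{uv}(y_u+y_v)^2,\qquad y^\top Ly=\sum_{uv\in E}w_{uv}(y_u-y_v)^2 .
\]
With eigenvalues listed in increasing order, set
\begin{equation}\label{Eq:Lambda}
\lambda=\begin{cases}\lambda_2(L)&\text{if $H$ is bipartite,}\\ \min\{\lambda_1(J),\lambda_2(L)\}&\text{otherwise,}\end{cases}
\qquad T=\frac{320\log n}{\lambda},\qquad S=T^{-1/2}.
\end{equation}
Throughout, we assume that $T$ is at most a sufficiently small constant. Since $\lambda\leq n/4$, this makes $n$ large, and we have $T\geq1/\lambda\geq1/n$ and $2S\leq n$. In this section and the next, all implied constants are absolute.

The walk lives on a set $Z$ of \emph{states}. If $H$ is not bipartite, there are two states $v^+$ and $v^-$ \emph{over} each vertex $v$. If $H$ is bipartite, we keep only $v^+$ for $v$ in one class and only $v^-$ for $v$ in the other. Put $N=|Z|\leq2n$. The \emph{links} of an edge $uv$ are those of the pairs $\{u^+,v^-\}$ and $\{v^+,u^-\}$ that lie in $Z$. For $x\in\R^E$ and $f\in\R^Z$, let
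\[
\En_x(f)=\sum_{e\in E}x_e\sum_{\{a,b\}\text{ link of }e}\big(f(a)-f(b)\big)^2 .
\]
The matrix of $\En_w$ is $L$ in the bipartite case. Otherwise it acts as $L$ on functions with $f(v^+)=f(v^-)$ and as $J$ on functions with $f(v^+)=-f(v^-)$. In both cases,
\begin{equation}\label{Eq:Gap}
\En_w(f)\geq\lambda|f|_2^2\qquad\text{for all }f\perp\ones .
\end{equation}

A \emph{configuration} is a triple $(A,F,s)$ with $A\in\Omega$, $A\subseteq F\subseteq E$ and $0\leq s\leq S$. One should think of $A$ as the hidden graph and of $F$ as the set of pairs not yet deleted at time $s$. The \emph{rates} of the configuration are
\[
c_e=\begin{cases}q_e&\text{if }e\in A,\\ p_e+s&\text{if }e\in F\setminus A,\\ 0&\text{if }e\notin F.\end{cases}
\]
They are at most $\kappa:=1+s$, and $\kappa T\leq2\sqrt T$. Orient the links of each $e\in A$ from the positive state to the negative state, and orient all other links the opposite way. The \emph{alternating walk} is the continuous-time Markov chain on $Z$ that follows each oriented link of $e$ at rate $c_e$.

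We write $c(a,b)$ for its jump rates, $t_a=\sum_bc(a,b)$ for its exit rates, $Q$ for its generator, and $h_r=\exp(rQ)$. A \emph{stationary vector} is a vector $\pi\geq0$ with $\pi^\top Q=0$ and $\sum_a\pi(a)=N$. The configuration is \emph{admissible} if its walk has a stationary vector with entries in $[\frac12,2]$ and
\begin{equation}\label{Eq:Poincare}
\En_c(f)\geq\tfrac14\lambda|f|_2^2\qquad\text{for all }f\perp\ones .
\end{equation}
The walk is then irreducible, so $\pi$ is unique.

\begin{lemma}\label{Lem:Start}
For every $A\in\Omega$, the configuration $(A,E,0)$ is admissible, with $\pi=\ones$.
\end{lemma}

\begin{proof}
The total rate out of $v^+$ minus the total rate into $v^+$ equals
\[
\sum_{e\ni v,\,e\in A}(1-p_e)-\sum_{e\ni v,\,e\notin A}p_e=\deg_A(v)-\sum_{e\ni v}p_e=0 .
\]
At $v^-$ the two sums are exchanged. Also $c_e\geq w_e$, so \eqref{Eq:Poincare} follows from \eqref{Eq:Gap}.
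\end{proof}

\begin{lemma}\label{Lem:Mix}
In an admissible configuration, $t_a\geq\lambda/40$ for all $a$, and the exit rates of two states over the same vertex differ by a factor of at most $4$. Moreover,
\begin{equation}\label{Eq:Mix}
\big|h_r(a,b)-\pi(b)/N\big|\leq2\exp(-\lambda r/32).
\end{equation}
The right side is at most $2n^{-10}$ for $r\geq T$.
\end{lemma}

\begin{proof}
Since $\pi(a)t_a=\sum_b\pi(b)c(b,a)$, the total rate into $a$ lies between $t_a/4$ and $4t_a$. Applying \eqref{Eq:Poincare} to the centered indicator of $a$ gives $5t_a\geq\lambda/8$. The total rate into $v^+$ is the exit rate of $v^-$, which gives the second claim.

Let $\langle f,g\rangle_\pi=\sum_a\pi(a)f(a)g(a)$. By stationarity,
\begin{equation}\label{Eq:Dirichlet}
-2\langle f,Qf\rangle_\pi=\sum_{a,b}\pi(a)c(a,b)\big(f(a)-f(b)\big)^2\geq\tfrac12\En_c(f).
\end{equation}
If $\langle f,\ones\rangle_\pi=0$ and $\bar f$ is the unweighted mean of $f$, the right side is at least $\frac\lambda8|f-\bar f|_2^2\geq\frac\lambda{16}\|f\|_\pi^2$. Hence $\|h_rf\|_\pi\leq\exp(-\lambda r/32)\|f\|_\pi$ for such $f$. Now take $f$ to be the indicator of $b$ minus $\pi(b)/N$, and use $\|f\|_\pi\leq\sqrt2$ and $|\cdot|_\infty\leq\sqrt2\,\|\cdot\|_\pi$.
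\end{proof}

For an admissible configuration, the inverse of $-Q$ away from its kernel is
\[
\Gamma=\int_0^\infty\big(h_r-\ones\pi^\top/N\big)\,dr .
\]
It satisfies
\begin{equation}\label{Eq:Green}
Q\Gamma=\ones\pi^\top/N-I,\qquad\pi^\top\Gamma=0 .
\end{equation}
We need three bounds on its columns.

\begin{proposition}\label{Prop:Green}
In an admissible configuration, each column $f=\Gamma(\cdot,z)$ satisfies:
\begin{enumerate}[{\bf (a)}]
\item $|f(a)-f(b)|\leq3/t_z$ for all $a,b\in Z$;
\item $\sum_{a,b}c(a,b)\big(f(a)-f(b)\big)^2\leq24/t_z$;
\item $\sum_{a,b}t_a^{-1}c(a,b)\,|f(a)-f(b)|=O(T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g(a)=\int_0^Th_r(a,z)\,dr\geq 0$. By \eqref{Eq:Mix}, the function $f-g$ is within $n^{-10}$ of a constant. The product $t_zg(a)$ is the expected number of departures from $z$ by time $T$, for the walk started at $a$. The walk enters $z$ at rate at most $\kappa$, so $t_zg(a)\leq1+\kappa T\leq2$. Since $t_z\leq n^2$, this proves {\bf (a)}.

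By \eqref{Eq:Dirichlet} and \eqref{Eq:Green}, the sum in {\bf (b)} is at most $4\pi(z)f(z)$. As $\pi^\top f=0$, the function $f$ takes a nonpositive value, so $f(z)\leq3/t_z$ by {\bf (a)}.

For {\bf (c)}, note that $Qg(a)\leq h_T(a,z)$, and therefore
\[
\sum_b\frac{c(a,b)}{t_a}\big(g(a)+g(b)\big)=2g(a)+\frac{Qg(a)}{t_a}\leq2g(a)+\frac{40\,h_T(a,z)}{\lambda}.
\]
For every $r$ we have $\sum_ah_r(a,z)\leq2\sum_a\pi(a)h_r(a,z)=2\pi(z)\leq4$. The sum in {\bf (c)} is thus at most $8T+160/\lambda+2Nn^{-10}=O(T)$.
\end{proof}

\section{Switching Along Random Cycles}\label{Sec:Switch}

In this section we fix $F$ and $s$, and we compare the graphs that contain a given edge with those that do not. Give each $A\in\Omega$ with $A\subseteq F$ the weight
\begin{equation}\label{Eq:Weight}
\omega(A)=\prod_{e\in A}(p_e+s)\prod_{e\in F\setminus A}q_e ,
\end{equation}
and let $h^A_r$ be the transition matrix for $(A,F,s)$. Sums over $A$ range over these graphs.

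\begin{proposition}\label{Prop:Switch}
Let $e\in F$, and let $\{x,y\}$ be a link of $e$ with $x$ negative and $y$ positive. Then
\[
\big(1-O(\kappa T)\big)\,q_e\sum_{\substack{A\ni e\\ (A,F,s)\ \mathrm{admissible}}}\omega(A)\,h^A_{3T}(x,y)\;\leq\;(p_e+s)\sum_{A\not\ni e}\omega(A)\,h^A_{3T}(y,x).
\]
\end{proposition}

\begin{proof}
Let $A\ni e$, and let $\gamma\colon[0,3T]\to Z$ be a trajectory of its walk from $x$ to $y$. Let $e_1,\dots,e_m$ be the edges used by the jumps of $\gamma$, and put $e_0=e$. With respect to counting measure on the sequence of states and Lebesgue measure on the jump times, $\gamma$ has density
\[
\rho_A(\gamma)=\prod_{i=1}^mc_{e_i}\cdot\exp\Big(-\int_0^{3T}t_{\gamma(r)}\,dr\Big).
\]
Let $\ell(uv)$ be the time that $\gamma$ spends over $u$ or $v$, and define
\begin{equation}\label{Eq:XY}
X=\sum_{i=0}^m\ell(e_i),\qquad Y=\#\{(i,j):0\leq i<j\leq m,\ e_i=e_j\}.
\end{equation}

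Suppose that $Y=0$. Together with the oriented link $y\to x$, the trajectory forms a closed walk whose edges are distinct and lie alternately in $A$ and in $F\setminus A$. The symmetric difference $A'=A\,\triangle\,\{e_0,\dots,e_m\}$ therefore belongs to $\Omega$, is contained in $F$, and omits $e$. Passing from $A$ to $A'$ reverses the links of $e_0,\dots,e_m$. Hence the time reversal $\gamma'$ of $\gamma$ is a trajectory from $y$ to $x$ for the walk of $A'$. The map $(A,\gamma)\mapsto(A',\gamma')$ is injective and preserves the reference measure.

For each edge of $F$, the product of its rate and its factor in \eqref{Eq:Weight} does not depend on whether the edge lies in $A$. Marking quantities for $A'$ with primes, we obtain
\[
\omega(A)\prod_{i=0}^mc_{e_i}=\omega(A')\prod_{i=0}^mc'_{e_i}.
\]
If the state $a$ lies over $v$, then $t'_a-t_a$ is at most $\kappa$ times the number of $e_i$ that contain $v$. Consequently,
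\[
q_e\,\omega(A)\rho_A(\gamma)\exp(-\kappa X)\leq(p_e+s)\,\omega(A')\rho_{A'}(\gamma').
\]
Sum this over admissible $A\ni e$ and integrate over the trajectories with $Y=0$. On the right, we get at most the right side of the proposition. On the left, use $\exp(-\kappa X)1_{\{Y=0\}}\geq1-\kappa X-Y$ and Lemma~\ref{Lem:Loops} below.
\end{proof}

The estimate left to prove says that the cycle rarely meets itself.

\begin{lemma}\label{Lem:Loops}
In an admissible configuration, let $\gamma$ be the walk from $x$, conditioned to be at $y$ at time $3T$. Then the quantities in \eqref{Eq:XY} satisfy $\E X=O(T)$ and $\E Y=O(\kappa T)$.
\end{lemma}

\begin{proof}
Divide $[0,3T]$ into three equal intervals. Each contribution to $X$ or $Y$ involves at most two instants, and so it avoids one of the intervals. It is therefore enough to bound $X$ and $Y$ after discarding the jumps and the time in one fixed interval.

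What remains is an initial piece of $\gamma$, from $x$ to some state $a$, and a final piece, from some state $b$ to $y$. Read the final piece backwards. Consider two independent walks of the same durations as these pieces: the alternating walk from $x$, and its time reversal from $y$. The latter has rates $\pi(z')c(z',z)/\pi(z)\leq4\kappa$ from $z$ to $z'$, and it has the same exit rates $t_z$. With respect to these two walks, our pair of pieces has density
\[
\frac{h_T(a,b)\,\pi(y)}{\pi(b)\,h_{3T}(x,y)}\leq2,
\]
by \eqref{Eq:Mix}. So we may work with two independent unconditioned walks, each of duration at most $2T$.

For a vertex $v$, let $t_v$ be the least exit rate of a state over $v$, and put $R(uv)=1/t_u+1/t_v$. Since $H$ is simple, either walk enters the set of states over $v$ at rate at most $4\kappa$. From any starting state, its expected number of visits to this set is at most $1+8\kappa T\leq2$. It follows that:
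\begin{enumerate}[(i)]
\item the expected time spent over $v$ is at most $2/t_v$;
\item the expected number of jumps along edges containing $v$ is at most $4$.
\end{enumerate}
Next, the expected sum of $1/t_z$ over the sources $z$ of all jumps equals the duration of the walk. The target of each jump but the last is the source of the next. By Lemma~\ref{Lem:Mix}, we conclude that
\begin{equation}\label{Eq:SumR}
\E\sum_{i\geq1}R(e_i)=O(T+1/\lambda)=O(T).
\end{equation}

Consider a jump along $e_i$. By (i), the strong Markov property and independence, the expected time spent over the ends of $e_i$, either later by the same walk or at any time by the other, is at most $4R(e_i)$. By \eqref{Eq:SumR}, these times contribute $O(T)$ to $\E X$. During them, $e_i$ is used again at rate at most $4\kappa$. So the pairs with $i,j\geq1$ contribute $O(\kappa T)$ to $\E Y$.

We must also count the time that a walk spends over the ends of an edge before jumping along it. By (ii), each instant is counted at most $4$ times in expectation, which contributes $O(T)$ to $\E X$. Finally, $\ell(e_0)\leq3T$, and the expected number of jumps along $e_0$ is $O(\kappa T)$.
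\end{proof}

\begin{corollary}\label{Cor:Edge}
For every $e\in E$,
\[
\frac{\P(e\in G^*(p))}{\P(e\notin G^*(p))}=\big(1+O(T)\big)\frac{p_e}{q_e}.
\]
In particular, $\P(e\in G^*(p))\leq2p_e$.
\end{corollary}

\begin{proof}
Take $F=E$ and $s=0$, so that $\omega$ is proportional to the law of $G^*(p)$. By Lemmas~\ref{Lem:Start} and~\ref{Lem:Mix}, every configuration is admissible and every entry of $h^A_{3T}$ is $(1+O(n^{-9}))/N$. Proposition~\ref{Prop:Switch} gives the upper bound. For the lower bound, apply the upper bound to the complement of $G^*(p)$ in $E$, which has the law of $G^*(q)$ and the same $\lambda$.
\end{proof}

\section{Analysis of the Stationary Vector Under Deletions}\label{Sec:Stationary}

We now describe the deletions. Let $\tau_e$, for $e\in E$, be independent random variables with $\P(\tau_e>s)=p_e/(p_e+s)$. Given $A\in\Omega$, put
\begin{equation}\label{Eq:Deletion}
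F_s=A\cup\{e:\tau_e>s\}.
\end{equation}
An edge $e\in F_s\setminus A$ is deleted at rate $1/(p_e+s)=1/c_e$, and until then $c_e$ grows at unit speed. Thus every rate of $(A,F_s,s)$ is a martingale in $s$.

We show that the stationary vector is almost a martingale as well. Entrywise estimates for stationary vectors of random chains have been obtained by other methods in \cite{CF,CFMW}; see \cite{YM} for recent results on general graphs. From here on, constants and the required smallness of $T$ may depend on $k$.

\begin{proposition}\label{Prop:Stationary}
For every $k\geq1$ there is a constant $C_1$ such that the following holds for each $A\in\Omega$. With probability at least $1-n^{-k-5}$, all configurations $(A,F_s,s)$ with $0\leq s\leq S$ are admissible, and their stationary vectors satisfy
\begin{equation}\label{Eq:Good}
|\pi_s-\ones|_\infty\leq C_1\sqrt{(1+s)T}.
\end{equation}
\end{proposition}

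\begin{proof}
Let $\sigma$ be the infimum of the times at which the configuration is not admissible, with $\sigma=S$ if there are none. By Lemma~\ref{Lem:OneStep} below, the walk is irreducible up to and including time $\sigma$. By Lemma~\ref{Lem:Start}, $\pi_0=\ones$.

Fix a state $z$. At a time $s<\sigma$, write $\pi=\pi_s$ and $f=\Gamma(\cdot,z)$, and let $\pi^e$ be the stationary vector that would result from deleting $e$. Between deletions, differentiating $\pi^\top Q=0$ and using \eqref{Eq:Green} gives $\dot\pi^\top=\pi^\top\dot Q\,\Gamma$. That is,
\[
\dot\pi(z)=\sum_{e\in F_s\setminus A}\ \sum_{a\to b\text{ link of }e}\pi(a)\big(f(b)-f(a)\big).
\]
The deletion of $e$ occurs at rate $1/c_e$ and changes $\pi(z)$ by the amount \eqref{Eq:Jump} below. The first-order terms cancel, and the total drift of $\pi(z)$ is
\[
D_s=\sum_{e\in F_s\setminus A}\ \sum_{a\to b\text{ link of }e}\big(\pi(a)-\pi^e(a)\big)\big(f(b)-f(a)\big).
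\]
Lemma~\ref{Lem:OneStep} gives $|\pi(a)-\pi^e(a)|\leq24c_e/t_a$. Hence $D_s=O(T)$, by Proposition~\ref{Prop:Green}~{\bf (c)}.

The process $\mathcal M_s=\pi_{s\wedge\sigma}(z)-1-\int_0^{s\wedge\sigma}D_r\,dr$ is a martingale. By Lemma~\ref{Lem:OneStep}, a jump at time $s$ has size $O((1+s)/\lambda)$. Its predictable quadratic variation grows at rate
\[
\sum_{e\in F_s\setminus A}\frac{(\pi^e(z)-\pi(z))^2}{c_e}\leq32\sum_{a,b}c(a,b)\big(f(a)-f(b)\big)^2=O(1/\lambda),
\]
by \eqref{Eq:Jump} and Proposition~\ref{Prop:Green}~{\bf (b)}.

We use Freedman's inequality in continuous time \cite[Lemma~2.1]{vdG}. It states that a martingale starting at $0$, with jumps at most $b$ in size and predictable quadratic variation at most $v$, reaches absolute value $x$ with probability at most $2\exp(-x^2/(2v+2bx))$. For an integer $1\leq j\leq S+1$, apply it on $[0,j]$, where $b$ and $v$ are $O(j/\lambda)$. Take $x=C_2\sqrt{jT}$, which is at most $1$ for small $T$. The exponent is then at least a constant multiple of $C_2^2\log n$ in size.

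Choose $C_2$ large and take a union bound over $j$ and $z$. The drift contributes $O(sT)=O(\sqrt{sT})$. So, with probability at least $1-n^{-k-6}$, the bound \eqref{Eq:Good} holds for all $s\leq\sigma$. By Lemma~\ref{Lem:Gap} below, with probability at least $1-n^{-k-6}$ the bound \eqref{Eq:Poincare} holds for all $s\leq S$.

Suppose that both events occur. Then $|\pi_\sigma-\ones|_\infty=O(T^{1/4})\leq\frac14$, so the configuration at $\sigma$ is admissible. If $\sigma<S$, right continuity would keep it admissible for some time afterwards, contrary to the definition of $\sigma$. Hence $\sigma=S$.
\end{proof}

It remains to prove the two lemmas just used. The first rests on the classical perturbation formula for Markov chains \cite{Sch}.

\begin{lemma}\label{Lem:OneStep}
Let $(A,F,s)$ be admissible and $e\in F\setminus A$. Then the walk of $(A,F\setminus\{e\},s)$ is irreducible. Its stationary vector $\pi^e$ satisfies
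\begin{equation}\label{Eq:Jump}
\pi^e(z)-\pi(z)=-c_e\sum_{a\to b\ \mathrm{link\ of}\ e}\pi^e(a)\big(\Gamma(b,z)-\Gamma(a,z)\big),
\end{equation}
as well as $|\pi^e|_\infty\leq4$ and $|\pi^e(z)-\pi(z)|\leq24c_e/t_z$.
\end{lemma}

\begin{proof}
Let $Q'$ be the new generator and $\pi^e$ any stationary vector for it. By \eqref{Eq:Green},
\[
(\pi^e)^\top(Q-Q')\Gamma=(\pi^e)^\top Q\Gamma=(\pi-\pi^e)^\top,
\]
which is \eqref{Eq:Jump}. Since $e$ has at most two links, Proposition~\ref{Prop:Green}~{\bf (a)} gives $|\pi^e(z)-\pi(z)|\leq6c_e|\pi^e|_\infty/t_z$. Here $c_e/t_z=O(\sqrt T)$ is small, so both bounds follow, and $\pi^e$ has no zero entry. A chain whose stationary vectors all have full support is irreducible.
\end{proof}

\begin{lemma}\label{Lem:Gap}
For each $A\in\Omega$, with probability at least $1-n^{-k-6}$, the configuration $(A,F_s,s)$ satisfies \eqref{Eq:Poincare} for all $s\leq S$.
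\end{lemma}

\begin{proof}
Fix $s_0\leq S$. On the interval $[s_0,s_0+1/n]$ we have $c_e\geq x_e$, where $x_e=q_e$ for $e\in A$ and $x_e=(p_e+s_0)1_{\{\tau_e>s_0+1/n\}}$ otherwise. The $x_e$ are independent, lie in $[0,2S]$, and satisfy $\E x_e\geq w_e-1/n$. On $\ones^\perp$, the form $\En_x$ is thus a sum of independent positive semidefinite matrices of norm at most $4S$. By \eqref{Eq:Gap}, its mean has least eigenvalue at least $\lambda-2\geq\lambda/2$.

The matrix Chernoff inequality \cite[Theorem~1.1]{Tropp} applies to such a sum. If the summands have dimension $m$ and norm at most $b$, and the mean has least eigenvalue $\mu$, then the sum has an eigenvalue below $\mu/2$ with probability at most $m\exp(-\mu/(8b))$. So \eqref{Eq:Poincare} fails somewhere on our interval with probability at most
\[
2n\exp\big(-\lambda/(64S)\big)=2n^{1-5/\sqrt T}.
\]
At most $n^2$ such intervals cover $[0,S]$, and $T$ is small.
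\end{proof}

\section{Proof of Theorem~\ref{Thm:Main}}\label{Sec:Proof}

We first prove the sandwich theorem in the setting of Section~\ref{Sec:Walk}. For $\eps\in\R$, let $p^{(\eps)}$ be obtained from $p$ by multiplying all the odds $p_e/q_e$ by $\exp(\eps)$.

\begin{theorem}\label{Thm:General}
For every $k\geq1$ there is a constant $C$ with the following property. Let $H=(V,E)$ be a simple graph on $n\geq3$ vertices, let $p\in(0,1)^E$ satisfy $\Omega\neq\emptyset$, and define $\lambda$ by \eqref{Eq:Lambda}. If $\eps:=C\sqrt{\log n/\lambda}\leq1$, then there is a coupling in which
\[
G\big(p^{(-\eps)}\big)\subseteq G^*(p)\subseteq G\big(p^{(\eps)}\big)
\]
with probability at least $1-n^{-k}$.
\end{theorem}

\begin{proof}
For large $C$, the hypothesis makes $T$ as small as we need. It suffices to construct the upper inclusion with failure probability at most $n^{-k}/2$. The lower inclusion then follows by replacing $p$ with $q$ and taking complements, and the two couplings can be joined along $G^*(p)$.

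Let $A$ have the law of $G^*(p)$, independently of the $\tau_e$, and define $F_s$ by \eqref{Eq:Deletion}. Suppose that we observe the deletions up to time $s$, and that $F_s=F$. As a function of $A\subseteq F$, the likelihood of this observation is proportional to $\prod_{e\in F\setminus A}p_e/(p_e+s)$. The conditional law $\P_{F,s}$ of $A$ is therefore proportional to the weight \eqref{Eq:Weight}, and it depends only on $F$ and $s$. It follows that $(F_s)$ by itself is a Markov process, in which $e\in F$ is deleted at rate
\[
\nu_e(F,s)=\frac{\P_{F,s}(e\notin A)}{p_e+s}.
\]

We bound these rates from below. Call a configuration \emph{bad} if it is not admissible or violates \eqref{Eq:Good}, and put
\[
b(F,s)=\P_{F,s}\big((A,F,s)\text{ is bad}\big),\qquad b_e(F,s)=\P_{F,s}\big((A,F,s)\text{ is bad and }e\in A\big).
\]
Proposition~\ref{Prop:Stationary} holds for each fixed $A$. Together with Corollary~\ref{Cor:Edge}, it gives
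\begin{equation}\label{Eq:Bad}
\E\,b(F_s,s)\leq n^{-k-5},\qquad\E\,b_e(F_s,s)\leq2p_en^{-k-5}.
\end{equation}
By \eqref{Eq:Mix}, in a configuration that is not bad, every entry of $Nh_{3T}$ is $1+O(\sqrt{(1+s)T})$. In a bad one, every entry is at most $N$. So for $e\in F$, Proposition~\ref{Prop:Switch} yields
\[
(1-\eta)\,q_e\big(\P_{F,s}(e\in A)-b_e\big)\leq(p_e+s)\big(\P_{F,s}(e\notin A)+Nb\big),
\]
where $\eta=\eta(s)=C_3\sqrt{(1+s)T}\leq\frac12$ for a constant $C_3$. Solving for $\P_{F,s}(e\notin A)$, we find that
\begin{equation}\label{Eq:Hazard}
\nu_e(F,s)\geq\mu_e(s)-\frac{b_e(F,s)}{p_e+s}-2Nb(F,s),
\qquad\mu_e(s):=\frac1{p_e+s}-\frac1{1+s-\eta q_e}\geq0 .
\end{equation}

We now build the coupling. Take independent Poisson processes $\Pi_e$ of unit intensity on $[0,S]\times[0,\infty)$. Generate $(F_s)$ from $F_0=E$ by deleting $e$ at the first point $(s,\xi)\in\Pi_e$ with $\xi\leq\nu_e(F_{s-},s)$. Then draw $A$ from $\P_{F_S,S}$. This $A$ has the law of $G^*(p)$, and $A\subseteq F_S$.

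Let $G^+$ be the set of edges $e$ for which $\Pi_e$ has no point $(s,\xi)$ with $\xi\leq\mu_e(s)$. The edges of $G^+$ are independent. We have $F_S\subseteq G^+$ unless some $\Pi_e$ has a point with $e\in F_{s-}$ and $\nu_e(F_{s-},s)<\xi\leq\mu_e(s)$. By \eqref{Eq:Bad} and \eqref{Eq:Hazard}, the expected number of such points is at most
\[
|E|\,S\,(2+2N)\,n^{-k-5}\leq n^{-k}/2 .
\]

Finally, we estimate the edge probabilities of $G^+$. We have
\[
\frac1{1+s-\eta q_e}\leq\frac1{1+s}+\frac{2\eta q_e}{(1+s)^2}
\qquad\text{and}\qquad
\int_0^S\frac{2\eta(s)}{(1+s)^2}\,ds\leq4C_3\sqrt T .
\]
Since $S=T^{-1/2}$, it follows that
\[
\P(e\in G^+)=\exp\Big(-\int_0^S\mu_e(s)\,ds\Big)\leq p_e\,\frac{1+S}{p_e+S}\exp\big(4C_3q_e\sqrt T\big)\leq p_e\exp\big((4C_3+1)q_e\sqrt T\big).
\]
On the other hand, for $0\leq\eps\leq1$,
\[
p^{(\eps)}_e=\frac{p_e}{1-q_e(1-\exp(-\eps))}\geq p_e\exp(q_e\eps/2).
\]
So $\P(e\in G^+)\leq p^{(\eps)}_e$ once $C$ is large. Adding independent edges to $G^+$ produces a copy of $G(p^{(\eps)})$ that contains it.
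\end{proof}

Now let $H$ be complete, and let $p$ come from a $\beta$ that fits $d$. All graphs with degrees $d$ are equally likely under $G(\beta)$, so $G^*(p)=G_d$. Also $G(p^{(\pm\eps)})=G(\beta\pm\eps/2)$, and we may widen the sandwich by removing and adding independent edges. Theorems~\ref{Thm:Main} and~\ref{Thm:Edge} therefore follow from Theorem~\ref{Thm:General} and Corollary~\ref{Cor:Edge}, once we know that $\lambda=1/\|J^{-1}\|_2$. This is the content of our last lemma.

\begin{lemma}
For the $\beta$-model, $\lambda_2(L)\geq\lambda_1(J)$.
\end{lemma}

\begin{proof}
Order the vertices so that $\beta_1\leq\dots\leq\beta_n$. Let $\varphi(x)=\exp(x)/(1+\exp(x))^2$, and put $W_{ij}=\varphi(\beta_i+\beta_j)$ for all $i,j$, including $i=j$. Since $\varphi$ is log-concave, every $2\times2$ minor of $W$ is nonpositive. Let $D$ be the diagonal matrix of row sums of $W$. Then $L=D-W$, and $D+W-J$ is positive semidefinite.

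Put $\alpha=\lambda_1(J)$, so that $\alpha\leq J_{ii}<D_{ii}$ for all $i$. Let $\theta_1\geq\dots\geq\theta_n$ be the eigenvalues of
\[
K=(D-\alpha I)^{-1/2}\,W\,(D-\alpha I)^{-1/2}.
\]
We have $\theta_1>0$. We also have $\theta_n\geq-1$, because $D+W-\alpha I$ is positive semidefinite. The negative of the second compound matrix of $K$ is entrywise nonnegative, and its eigenvalues are $-\theta_i\theta_j$ for $i<j$. By the Perron--Frobenius theorem, the largest of these is the spectral radius. Thus
\[
\theta_1\theta_2\leq\max_{i<j}(-\theta_i\theta_j)\leq\theta_1,
\]
so $\theta_2\leq1$. Hence $I-K$ has at most one negative eigenvalue, and the same is true of the congruent matrix $L-\alpha I$.
\end{proof}

\section{Open Problems}\label{Sec:Problems}

The hypothesis of Theorem~\ref{Thm:Main} has the right order for regular graphs, and Example~\ref{Ex:Split} shows that the diagonal of $J$ cannot replace it. We do not claim that it is necessary for every sequence. The proof lets the walk mix over all of $Z$, while the fluctuations in Section~\ref{Sec:Stationary} depend only on the diagonal of its inverse.

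\begin{problem}
Suppose that $\max_i(J^{-1})_{ii}\log n\to0$. Can $G_d$ be coupled to lie between $G(\beta-\eps)$ and $G(\beta+\eps)$, with high probability, for some $\eps\to0$?
\end{problem}

For regular graphs, only the constant in Corollary~\ref{Cor:Regular} is left to determine. The extreme degrees of $G(n,p)$ suggest its value.

\begin{problem}
If $np(1-p)\gg\log n$, does Corollary~\ref{Cor:Regular} hold with $C=\sqrt2+o(1)$ and probability $1-o(1)$?
\end{problem}

Lastly, the maximum entropy distributions studied in \cite{HLW,HW} include models with geometric and exponential edge weights. Our deletion process uses the fact that each edge takes only two values.

\begin{problem}
Prove an entrywise sandwich theorem for uniformly random weighted graphs with given degrees, with these distributions as the upper and lower bounds.
\end{problem}

\end{document}
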